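\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{thm-restate}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Inb}{\mathrm{In}}
\newcommand{\Outb}{\mathrm{Out}}
\newcommand{\family}{\mathcal{F}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Directed Hopsets Below the Square Root\\ in Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A hopset of hopbound $\beta$ for a weighted directed graph $G=(V,E)$ is a set of additional edges that decreases no distance and lets every distance be approximated by a path with at most $\beta$ edges. Its analogue for reachability is a shortcut set.

On sparse graphs, the best hopbound known to be achievable in almost linear time is $|V|^{1/2+o(1)}$, both for shortcut sets [Jambulapati et~al., FOCS 2019] and for hopsets [Cao et~al., STOC 2020]. The known polynomial improvements need either polynomially more time [Kogan and Parter, ICALP 2022] or a denser graph [Ashvinkumar et~al., 2026].

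We show that, for an absolute constant $\varepsilon>0$, a $(1+o(1))$-approximate hopset of size $|V|^{1+o(1)}$ and hopbound $O(|V|^{1/2-\varepsilon})$ can be computed in randomized time $|E|^{1+o(1)}$. The algorithm is parallel. It implies that exact single-source shortest paths, in any directed graph with polynomially bounded integer weights, can be computed with almost linear work and $O(|V|^{1/2-\varepsilon})$ depth.

Our main tool is a decomposition with logarithmic overlap. We obtain it by extracting long chains from a coarse version of the reachability order, and by showing that around most vertices these chains define few distinct directions.
\end{abstract}

\section{Introduction}

Adding a few edges to a directed graph $G=(V,E)$, so that long paths can be replaced by paths with few edges, is the standard route to parallel algorithms for shortest paths. A \emph{$(\beta,\eta)$-hopset} is a set $H$ of weighted edges such that $G\cup H$ has the same distances as $G$ and, whenever $u$ reaches $v$, contains a $uv$-path with at most $\beta$ edges and weight at most $(1+\eta)d_G(u,v)$. The number $\beta$ is the \emph{hopbound}. Ignoring the weights gives a \emph{$\beta$-shortcut set}.

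This problem is a companion of minimum chain cover. Kogan and Parter~\cite{KP22b,KP23} developed their algorithms for chain covers and for shortcut sets together, and obtained superlinear running times for both. C\'aceres~\cite{Cac23} then computed minimum chain covers in almost linear time, and also the partial chain covers on which these shortcut sets are built. We ask what almost linear time can achieve for the second problem.

\medskip\noindent\textbf{The history of shortcut sets and hopsets.} Joining all reachable pairs in a random sample of vertices, as in the work of Ullman and Yannakakis~\cite{UY91}, gives hopbound $\Ot(\sqrt{|V|})$ with $O(|V|)$ edges. Kogan and Parter~\cite{KP22a} used chains to obtain shortcut sets of near-linear size and hopbound $\Ot(|V|^{1/3})$, and Bernstein and Wein~\cite{BW23} extended this bound to hopsets. Such shortcut sets can be computed in time $\Ot(|E||V|^{1/3}+|V|^{3/2})$~\cite{KP22b}; see~\cite{KP23,BBB25,BDH26} for later constructions. In the other direction, shortcut sets of linear size may need hopbound $\widetilde\Omega(|V|^{1/4})$~\cite{BH23}.

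\medskip\noindent\textbf{The state-of-the-art in almost linear time.} Fineman~\cite{Fin18} computed $\Ot(|V|^{2/3})$-shortcut sets in near-linear time. Jambulapati, Liu and Sidford~\cite{JLS19} lowered the hopbound to $|V|^{1/2+o(1)}$, and Cao, Fineman and Russell~\cite{CFR20} matched it for hopsets. This led to exact single-source shortest paths (SSSP) with almost linear work and depth $|V|^{1/2+o(1)}$~\cite{RHM23,CF23}, also with negative weights~\cite{ABC24}. Bals et~al.~\cite{BBB25} used the algorithm of C\'aceres to compute $O(\sqrt{|V|})$-shortcut sets deterministically in almost linear time. Recently, Ashvinkumar et~al.~\cite{ABPS26} obtained hopbound $|V|^{1/2+o(1)}/\rho$ in time $\Ot(|E|+|V|\rho^{4})$ for hopsets with constant $\eta$, and in time $\Ot(|E|+|V|\rho^{2\omega-2})$ for shortcut sets, where $\omega$ is the matrix multiplication exponent. When $|E|=|V|^{1+o(1)}$, none of these constructions goes below the exponent $1/2$ in almost linear time.

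\medskip
We go below this exponent on every directed graph.

\begin{restatable}{theorem}{mainTheorem}\label{thm:main}
There is a constant $\varepsilon>0$ with the following property. Given a directed graph $G=(V,E)$ with polynomially bounded non-negative integer weights, we can compute w.h.p.\ an $\bigl(O(|V|^{1/2-\varepsilon}),\,2^{-\sqrt{\log|V|}}\bigr)$-hopset with $|V|^{1+o(1)}$ edges, using $|E|^{1+o(1)}$ work and $O(|V|^{1/2-\varepsilon})$ depth.
\end{restatable}

In particular, an $O(|V|^{1/2-\varepsilon})$-shortcut set can be computed in almost linear time. Known reductions turn Theorem~\ref{thm:main} into an exact algorithm.

\begin{restatable}{corollary}{ssspCorollary}\label{cor:sssp}
Given a directed graph $G=(V,E)$ with polynomially bounded integer weights and no negative cycle, we can solve SSSP exactly w.h.p., using $|E|^{1+o(1)}$ work and $O(|V|^{1/2-\varepsilon})$ depth.
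\end{restatable}

Our $\varepsilon$ is extremely small, as it depends on the triangle removal lemma. Hence the bounds of~\cite{ABPS26} remain better on graphs that are not sparse. Our contribution is that the square root is not the limit at any density.

\medskip\noindent\textbf{Our approach.} The algorithms of~\cite{Fin18,JLS19,CFR20} recursively partition the vertices according to their relation to random pivots. A path is either shortcut through a pivot or broken into pieces. The exponent $1/2$ appears because the sum, over the pieces, of the square roots of the sizes of their subproblems stays about the same. A row of the directed grid shows that this sum need not decrease. In the grid, however, it is much better to use two partitions, one into horizontal strips and one into vertical strips.

We show that a similar improvement is always available. We extract long chains from a coarse order defined by the pivots, and every chain gives a monotone function whose level sets play the role of strips. After sampling some of these functions, every path that is not shortcut consists of a prefix lying in one strip and a remainder on which the sum of square roots drops. There are too many functions to recurse on all their strips. However, the places where three functions are pairwise transversal give a \emph{2-comparable set} of triples in the sense of Gowers and Long~\cite{GL21}, and so there are few such places. Elsewhere, logarithmically many partitions suffice. This resembles the broad--narrow analysis of Bourgain and Guth~\cite{BG11}.

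Several ingredients come from earlier work. Lemma~\ref{lem:ancestors} is a version of the key lemma of~\cite{Fin18,JLS19}. Removing long chains until the rest has small height is the idea behind the covers of~\cite{KP22a,KP22b}. Lemma~\ref{lem:local} combines the random ranks of Cohen~\cite{Coh97} with a random radius as in~\cite{CKR05}. Lemma~\ref{lem:triples} adapts the induction that Gowers and Long use for 2-increasing sequences. Controlling the error by using a pivot several recursion levels above its own comes from~\cite{CFR20}, and the rounding of weights from~\cite{KS97}.

Section~\ref{sec:levels} reduces the overlap of the strips, Section~\ref{sec:split} constructs them, and Section~\ref{sec:hopsets} analyzes the recursion.

\section{Notation and preliminaries}\label{sec:prelim}

\noindent\textbf{Parameters.} We write $[k]=\{1,\dots,k\}$. Let $N$ be the number of vertices of the input graph. We assume that $N$ is larger than a suitable constant and that the input has no isolated vertices. Put
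\[K=2^{\lceil\sqrt{\log N\log\log N}\rceil}.\]
The notation $\Ot$ hides factors polylogarithmic in $N$, all of which are smaller than $\sqrt K$. Note that $\poly(K)=N^{o(1)}$. An event holds \emph{w.h.p.} if it fails with probability at most $N^{-C}$, for a constant $C$ as large as we wish.

\medskip\noindent\textbf{Graphs.} Until Section~\ref{sec:hopsets}, we work with one subproblem: a directed graph with $n\le N$ vertices, $m$ edges and \emph{positive} integer weights $w$. Paths are simple, and $d(u,v)$ is the distance from $u$ to $v$. The \emph{measure} of a vertex set $X$ is $\mu(X)=|X|/n$.

A function $f$ on the vertices is \emph{monotone} if $f(x)\le f(y)$ for every edge $(x,y)$. A set is \emph{convex} if it contains every path whose two ends it contains. Thus a path that meets a convex set meets it in one subpath. Level sets of monotone functions are convex, and so are intersections of convex sets. If $X$ is convex, a convex set of the subgraph induced by $X$ is convex in the whole graph. Deleting edges preserves convexity.

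\medskip\noindent\textbf{Splittings.} A family $\family$ of vertex sets has \emph{load} $\lambda$ if its sets induce at most $\lambda n$ vertices and $\lambda m$ edges in total, counted with multiplicity. A \emph{splitting} of a path over $\family$ partitions its vertex sequence into subpaths $Q_1,\dots,Q_r$, called \emph{pieces}, and assigns to each $Q_a$ a \emph{host} $X_a\in\family$ containing it. Its \emph{cost} is $\sum_a\sqrt{\mu(X_a)}$. We bound costs with the Cauchy--Schwarz inequality
\begin{equation}\label{eq:cs}
\sum_{a=1}^r\sqrt{x_a}\le\sqrt{r\textstyle\sum_a x_a}.
\end{equation}

\medskip\noindent\textbf{Searches.} A procedure with a distance parameter $D\ge0$ is \emph{efficient} if it uses $\poly(K)(n+m)$ work and $\poly(K)(D+1)$ depth. Breadth-first search, with weights treated as delays, finds the distances up to $D$ from or to a vertex with $\Ot(n+m)$ work and $\Ot(D+1)$ depth.

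Give the vertices independent uniform \emph{ranks} in $(0,1)$; $O(\log N)$ bits of precision suffice. In a fixed nested sequence of vertex sets, the minimum rank takes $O(\log N)$ values in expectation and w.h.p., since these values are prefix minima of a random permutation. Consequently, within the same bounds we can find the minimum rank in the in-ball, or the out-ball, of a given radius at most $D$ around every vertex~\cite{Coh97}. We start a search from all vertices at once, and a vertex forwards a rank only if it improves its current minimum.

\begin{lemma}\label{lem:local}
Given a graph and $D>0$, we can efficiently delete some edges and partition the vertices into convex sets of the remaining graph, such that:
\begin{enumerate}
\item[(i)] every edge $e$ is deleted with probability $\Ot(w(e)/D)$;
\item[(ii)] w.h.p., for every $v$, the part containing $v$ has at most $16\,|\{u\mid d(u,v)\le D\}|$ vertices, where $d$ is the distance before the deletions;
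\item[(iii)] for every fixed path, w.h.p.\ each of its subpaths without deleted edges meets $\Ot(1)$ parts.
\end{enumerate}
\end{lemma}

\begin{proof}
Draw $\Theta(\log N)$ independent rankings. Let $a_\rho(v)$ be the size of the in-ball of radius $\rho$ around $v$. Let $\hat a_\rho(v)$ be the inverse of the median, over the rankings, of the minimum rank in this ball, capped at $4N$. The minimum of $a$ ranks is below $1/(4a)$ with probability at most $1/4$, and above $2/a$ with probability at most $e^{-2}$. Hence w.h.p.\ $a_\rho(v)/2\le\hat a_\rho(v)\le4a_\rho(v)$ for all $v$ and $\rho$.

Put $b_\rho(v)=\lfloor\log_2\hat a_\rho(v)\rfloor$, and choose $\rho$ uniformly in $[D/2,D]$. Delete the edges $e=(x,y)$ with $b_\rho(y)<b_\rho(x)$. If $\rho\ge w(e)$, then $b_\rho(y)\ge b_{\rho-w(e)}(x)$ by inclusion of balls. As a function of the radius, $b_\rho(x)$ is non-decreasing and has $O(\log N)$ jumps. Thus $e$ is deleted with probability $\Ot(w(e)/D)$. The $O(\log N)$ level sets of $b_\rho$, which we call \emph{buckets}, are now convex.

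Draw fresh ranks and choose $\rho'$ uniformly in $[0,D/2]$. The \emph{center} of $v$ is the vertex of minimum rank in the out-ball of radius $\rho'$ around $v$, in the subgraph induced by its bucket. Inside each bucket, delete the edges $e=(x,y)$ for which the center of $y$ has smaller rank than the center of $x$. Such a deletion requires that $\rho'<w(e)$, or that the minimum rank around $y$ changes between the radii $\rho'-w(e)$ and $\rho'$. This proves~(i). The parts are the sets of vertices with a common center. They are convex, since the rank of the center is now monotone in each bucket.

If $v$ has center $p$, its part has at most $a_\rho(p)\le2\hat a_\rho(p)\le4\hat a_\rho(v)\le16a_\rho(v)$ vertices, which proves~(ii). For~(iii), fix the buckets, $\rho'$, and a subpath $v_1,\dots,v_r$ inside one bucket. Let $U_i$ be the union of the out-balls of $v_i,\dots,v_r$. These sets are nested, so w.h.p.\ their minimum ranks take $O(\log N)$ values. If no edge of the subpath is deleted, then by monotonicity the center of $v_i$ is the vertex of minimum rank in $U_i$. A union bound over the subpaths completes the proof.
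\end{proof}

\section{Level sets with logarithmic overlap}\label{sec:levels}

In this section we replace the level sets of many monotone functions by a family of logarithmic load. We first need a counting lemma.

A set of integer triples is \emph{2-comparable} if, for any two of its triples, one is strictly smaller than the other in at least two coordinates. Equivalently, two triples that agree in one coordinate are strictly ordered, in the same direction, in the other two. Let $F(k)$ be the largest size of a 2-comparable subset of $[k]^3$. The triangle removal lemma gives $F(k)=o(k^2)$; see Tiskin~\cite{Tis07}, or Loh's proof in~\cite[Section~1]{GL21}. We need a polynomial saving, and we derive one from this bound.

\begin{lemma}\label{lem:triples}
There is a constant $c\in(0,1)$ such that $F(\ell)=O(\ell^{2-c})$.
\end{lemma}

\begin{proof}
Choose $\delta>0$, then an integer $\lambda$, and then an integer $k>8\lambda$, such that
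\[\delta^{1/4}\le\tfrac1{24},\qquad \delta^{-1}\lambda^{-1/3}\le\tfrac1{24},\qquad 3\lambda\delta^{-3}F(k)\le\tfrac{k^2}{24}.\]
Choose $\theta\in[3/5,2/3)$ with $k^{2-3\theta}\le2$. Let $R$ be a 2-comparable set with $n_i$ distinct values in coordinate $i$. We prove $|R|\le k(n_1n_2n_3)^\theta$ by induction on $n_1n_2n_3$. This gives the lemma with $c=2-3\theta$.

If, say, $n_1\le k$, then $|R|\le n_1\min(n_2,n_3)\le k(n_1n_2n_3)^\theta$. Otherwise, divide the values of each coordinate $i$ into $k$ nonempty intervals with at most $2n_i/k$ values each. This divides $R$ into \emph{boxes} indexed by $[k]^3$. For a box $B$, define $x_i(B)\in[0,1]$ so that its triples use $x_i(B)\cdot2n_i/k$ values in coordinate $i$. The triples with a given $i$-th value form a chain, so they meet at most $2k$ boxes. Therefore $\sum_Bx_i(B)\le k^2$.

Put $U=k(8n_1n_2n_3/k^3)^\theta$. By induction, $B$ has at most $U\bigl(x_1(B)x_2(B)x_3(B)\bigr)^\theta$ triples. By the choice of $\theta$, it suffices to prove $|R|\le Uk^2/8$. We divide the boxes into three kinds.

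First, the boxes with some $x_i(B)<\delta$ contain at most
\[U\delta^{\theta-1/3}\sum_B\bigl(x_1(B)x_2(B)x_3(B)\bigr)^{1/3}\le U\delta^{1/4}k^2\le Uk^2/24\]
triples, by the inequality of arithmetic and geometric means. At most $k^2/\delta$ boxes remain.

Second, as long as possible, remove a group of $\lambda$ remaining boxes whose indices agree in the same two coordinates. By induction, a group has at most $U\lambda^\theta$ triples. All groups together have at most $Uk^2\delta^{-1}\lambda^{-1/3}\le Uk^2/24$ triples.

Third, among the boxes that still remain, greedily select a fraction of at least $1/(3\lambda)$ such that no two selected indices agree in two coordinates. Draw one uniform value from each of the $3k$ intervals, independently. Keep a selected box if each of the three values drawn from its intervals is used by one of its triples. This happens with probability at least $\delta^3$. If the indices of two kept boxes agree in a coordinate, then the boxes contain two triples that agree in this coordinate. These triples are ordered in the same direction in the other two coordinates, and so the indices are strictly ordered in this direction too. The kept indices are thus 2-comparable. It follows that there are at most $3\lambda\delta^{-3}F(k)\le k^2/24$ boxes of the third kind, each with at most $U$ triples.
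\end{proof}

For the rest of the paper we fix the following powers of $K$:
\[M=K^{17},\qquad \tau=K^2M=K^{19},\qquad \ell=K^{\lceil376/c\rceil},\qquad q=\tau\ell.\]
A vertex set is \emph{small} if it contains at most a fraction $4/q$ of the vertices and induces at most a fraction $4/q$ of the edges.

\begin{lemma}\label{lem:levels}
Given monotone functions $f_1,\dots,f_M$ with values in $[q]$, we can efficiently compute a family of convex sets of load $O(\log K)$ with the following property. Every path contained in a small level set of some $f_j$ has a splitting over this family with at most $q$ pieces and cost $O(1/K)$.
\end{lemma}

\begin{proof}
\emph{Regions and chains.} Put $g_j=\lceil f_j/\tau\rceil$, which takes values in $[\ell]$. A \emph{$j$-slab} is a level set of $g_j$. A \emph{region} is a nonempty level set of the vector $(g_1,\dots,g_M)$, and we order the regions coordinatewise. A path meets at most $M\ell$ regions, and they form a chain.

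A region is \emph{heavy} if its measure is at least $(KM\ell)^{-2}$. A slab is \emph{wide} if its measure exceeds $M/\ell$. There are at most $\ell$ wide slabs over all coordinates, and every other slab has at most $K^{53}\ell$ heavy regions. In each slab that is not wide, greedily choose a maximal collection of disjoint chains, each consisting of $\ell/\tau$ heavy regions. A slab receives at most $T:=K^{72}$ chains.

A coordinate $i$ is \emph{live} at a region $\Omega$ if $\Omega$ lies on a chosen chain of its $i$-slab. In this case, let $I_i(\Omega)$ consist of $i$ and of every $j$ such that $\Omega$ is followed, on this chain, by at least $T$ regions with the same value of $g_j$ as $\Omega$. By looking at the next $T$ regions of the chain, we obtain:
\begin{equation}\label{eq:coherent}
\text{if $|I_i(\Omega)|\ge2$, at least $T$ heavy regions agree with $\Omega$ on all of $I_i(\Omega)$.}
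\end{equation}
We call $\Omega$ \emph{broad} if it has three live coordinates such that $j\notin I_i(\Omega)$ for every ordered pair $i\ne j$ among them.

\emph{There are few broad regions.} Fix three coordinates, and consider the regions that are broad because of them. In every slab of these coordinates that has chains, draw one chain uniformly and independently. Keep the considered regions that lie on the drawn chains of all their three slabs. Each is kept with probability at least $T^{-3}$.

Kept regions that agree in one of the three coordinates lie on a common chain. At most $T$ of them can share their values in two given coordinates $i$ and $j$, since otherwise the first would have $j\in I_i(\Omega)$. We can thus select a fraction $1/(3T)$ of the kept regions such that no two agree in two of the three coordinates. Their projections to these coordinates are distinct and form a 2-comparable subset of $[\ell]^3$. Summing over all choices of three coordinates, Lemma~\ref{lem:triples} bounds the number of broad regions by
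\[3M^3T^4F(\ell)=O(K^{339}\ell^{2-c}).\]
Call a slab \emph{bad} if it is wide or contains more than $\ell/\tau$ broad regions. Each region lies in $M$ slabs, so the second condition holds for $O(K^{375}\ell^{1-c})\le\ell$ slabs. Hence there are at most $2\ell$ bad slabs.

\emph{The family.} Suppose that $\Omega$ is not broad. Join two of its live coordinates $i\neq j$ if $j\in I_i(\Omega)$ or $i\in I_j(\Omega)$. No three are pairwise unjoined. By Mantel's theorem, any $r$ live coordinates contain at least $r^2/4-r/2$ joined pairs, so some $I_i(\Omega)$ contains at least $r/4$ of these coordinates. We can therefore greedily cover the live coordinates by $O(\log M)$ sets of the form $I_i(\Omega)$. Our family consists of:
\begin{itemize}
\item[--] for every $j$, the small level sets of $f_j$ that lie in bad $j$-slabs;
\item[--] all regions;
\item[--] for every heavy region $\Omega$ that is not broad, and every set $I$ of its cover, the level sets of $(f_i)_{i\in I}$ within $\Omega$.
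\end{itemize}
All these sets are convex. There are at most $2\ell\tau=2q$ sets of the first kind, so their load is at most $8$. The other sets have load $O(\log K)$. The construction is efficient, since apart from sorting and counting it only handles $\poly(K)$ heavy regions.

\emph{The splitting.} Let $P$ lie in a small level set $X$ of $f_j$. If its $j$-slab is bad, we use one piece with host $X$, of cost at most $2/\sqrt q$. Otherwise, we first cut $P$ into its intersections with the regions, and distinguish three cases.

The regions that are not heavy host their own pieces, at total cost at most $M\ell/(KM\ell)=1/K$.

The heavy regions that are broad, or at which $j$ is not live, also host their own pieces. The path meets at most $2\ell/\tau$ of them, because the slab is not bad and its collection of chains is maximal. Their total measure is at most $M/\ell$. By~\eqref{eq:cs}, their cost is at most $\sqrt{2M/\tau}=O(1/K)$.

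In each remaining region, take a set $I\ni j$ of its cover and cut $P$ by the level sets of $(f_i)_{i\in I}$. A new cut is caused by a change of some $f_i$ with $i\in I\setminus\{j\}$. By~\eqref{eq:coherent}, the current value of $g_i$ is then shared by at least $T$ heavy regions of the $j$-slab of $P$. For each $i$ there are at most $K^{53}\ell/T=\ell/\tau$ such values, and $f_i$ changes fewer than $\tau$ times along $P$ while $g_i$ has a given value. So there are at most $M\ell$ new cuts, and at most $2M\ell\le q$ pieces overall. The hosts in this last case are disjoint subsets of $X$, because $j\in I$. By~\eqref{eq:cs}, their cost is at most $\sqrt{2M\ell\cdot4/q}=O(1/K)$.
\end{proof}

\section{Splitting a graph with chains}\label{sec:split}

We now describe one step of our recursion, for a graph $G$ and a parameter $D>0$. Algorithm~\ref{alg:split} summarizes it. In this section, $d$ always denotes the distance in $G$ before any deletion.

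\begin{algorithm}[t]
\DontPrintSemicolon
\KwIn{A graph $G$ with $n$ vertices and a parameter $D>0$.}
\KwOut{A set of pivots and a collection of subgraphs of $G$.}
Sample pivots $S_1\subseteq S_2\subseteq S_3$ and delete the edges that leave their out-balls or enter their in-balls\;
Apply Lemma~\ref{lem:local} to every $1$-class, obtaining the clusters and the graph $G'$\;
Extract chains of cells, obtaining the chain functions and the function $h$\;
Sample $M$ chain functions and apply Lemma~\ref{lem:levels} to them in $G'$\;
$\family\gets$ the resulting family, the $2$-classes, the clusters, the cells and the layers\;
Apply Lemma~\ref{lem:local} separately to $G'[X]$ for every $X\in\family$\;
Discard the parts with more than $n/K$ vertices and group the tiny ones\;
\Return $S_3$ and the resulting subgraphs\;
\caption{\label{alg:split}One step of the decomposition.}
\end{algorithm}

\medskip\noindent\textbf{Pivots.} Put $q_1=q$, $q_2=K^2q$ and $q_3=K^5q$. Sample $q_3$ independent uniform vertices, called \emph{pivots}, and let $S_i$ consist of the first $q_i$ of them. Choose $\rho^+\in[2D,3D]$ and $\rho^-\in[3D,4D]$ uniformly. For a pivot $p$, let
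\[\Outb(p)=\{x\mid d(p,x)\le\rho^+\},\qquad \Inb(p)=\{x\mid d(x,p)\le\rho^-\}.\]
Delete the edges that leave some $\Outb(p)$ or enter some $\Inb(p)$. An edge $e$ is deleted with probability at most $2q_3w(e)/D$.

We write $x\preceq_iy$ if, for every $p\in S_i$,
\[x\in\Outb(p)\Rightarrow y\in\Outb(p)\qquad\text{and}\qquad y\in\Inb(p)\Rightarrow x\in\Inb(p).\]
This is a preorder, and we call its equivalence classes \emph{$i$-classes}. Every remaining edge $(x,y)$ satisfies $x\preceq_iy$. Thus the $i$-classes are convex, and a path of remaining edges meets at most $2q_i+1$ of them.

Next, apply Lemma~\ref{lem:local} with parameter $D$ to the remaining subgraph induced by each $1$-class. We call the resulting parts \emph{clusters}, and we let $G'$ be the graph left after these further deletions. From now on, convexity, monotonicity and smallness refer to $G'$.

A \emph{segment} is a path of $G'$ of weight at most $D$. A segment from $s$ to $t$ is \emph{bridged} if some pivot $p$ has $s\in\Inb(p)$ and $t\in\Outb(p)$. In this case $d(s,p)+d(p,t)\le7D$.

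There are numbers $\delta_i=O(\log N)/q_i$ such that w.h.p.\ the following hold for all $i$, all vertices $x,y$, and all unbridged segments from $s$ to $t$:
\begin{align}
x\preceq_iy\quad&\Longrightarrow\quad\mu\{u\mid d(u,x)\le2D,\ d(u,y)>3D\}\le\delta_i,\label{eq:net1}\\
s\preceq_ix\quad&\Longrightarrow\quad\mu\{u\mid d(x,u)\le3D,\ d(u,t)\le2D\}\le\delta_i.\label{eq:net2}
\end{align}
Indeed, there are at most $2n^2$ sets of these two forms, and they do not depend on the pivots. So w.h.p.\ $S_i$ meets each of them whose measure exceeds $\delta_i$. A pivot of $S_i$ in the first set contradicts $x\preceq_iy$. A pivot $p\in S_i$ in the second set has $x\in\Inb(p)$, hence $s\in\Inb(p)$, and it also has $t\in\Outb(p)$, so the segment would be bridged. We assume~\eqref{eq:net1} and~\eqref{eq:net2} from now on.

\medskip\noindent\textbf{Ancestors.} For a subpath $Q$ of a segment $P$, let
\[A(Q)=\{u\mid d(u,v)\le D\text{ and }u\preceq_3v\text{ for some }v\in Q\}.\]
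If $u\in A(Q)$, and $v$ is the last vertex of $Q$ or a later vertex of $P$, then $d(u,v)\le2D$ and $u\preceq_3v$. The \emph{reduced cost} of a splitting of $P$ is $\sum_a\sqrt{\mu(X_a\cap A(Q_a))}$. It is at most the cost.

\begin{lemma}\label{lem:ancestors}
Let $P$ be an unbridged segment. Let $B_1,\dots,B_r$ be the $i$-classes that it meets, in order, and put $Y_a=B_a\cap A(P\cap B_a)$. Then $\sum_a\mu(Y_a)\le4\delta_i$.
\end{lemma}

\begin{proof}
Let $P$ go from $s$ to $t$, and let $Y=\bigcup_aY_a$. Consider the pairs $(x,y)\in Y_{a'}\times Y_a$ with $a'\le a$. There are at least $|Y|^2/2$ of them. Every $x\in Y$ has $s\preceq_ix$, so by~\eqref{eq:net2} it is in at most $\delta_in$ such pairs $(x,y)$ with $d(x,y)\le3D$. Every $y\in Y_a$ is in the same $i$-class as the last vertex of $P\cap B_a$, so by~\eqref{eq:net1} it is in at most $\delta_in$ such pairs $(x,y)$ with $d(x,y)>3D$. Thus $|Y|^2/2\le2\delta_in|Y|$.
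\end{proof}

Take $i=1$. By Lemma~\ref{lem:local}, w.h.p.\ $P\cap B_a$ meets $\Ot(1)$ clusters, each of measure at most $16\mu(Y_a)$. Hence, for any fixed path of $G$, w.h.p.\ every unbridged segment $P$ contained in it satisfies:
\begin{equation}\label{eq:clusters}
\text{$P$ meets $\Ot(q)$ clusters, and their total measure is $\Ot(1/q)$.}
\end{equation}
By~\eqref{eq:cs}, the clusters give cost $\Ot(1)$, which corresponds to the exponent $1/2$. The rest of the construction gains a factor of about $K$.

\medskip\noindent\textbf{Chains.} A \emph{cell} is a nonempty intersection of a cluster and a $3$-class. Cells are convex, and we apply $\preceq_3$ to a cell through any of its vertices. A cluster is \emph{large} if its measure exceeds $K^2/q^2$. A cell is \emph{useful} if its measure is at least $(Kq_3)^{-2}$ and its cluster is not large. There are at most $K^{12}q^2\le q^3$ useful cells.

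A \emph{step} is a pair $(u,C)$, where $C$ is a useful cell, $u$ is a vertex of its cluster, $u\preceq_3C$ and $C\not\preceq_3u$. There are at most $K^{14}n$ steps, and initially all are \emph{alive}. Put $b=\lceil n/q^8\rceil$. We draw an arc $C'\to C$ between useful cells whenever at least $b$ alive steps $(u,C)$ satisfy $C'\preceq_3u$. The arcs strictly increase $\preceq_3$, so they form no cycle.

While there is a chain $C_0\to C_1\to\dots\to C_{q-1}$, we do the following. Define the \emph{chain function}
\[f(x)=\min\bigl(\{i\in[q-1]\mid x\preceq_3C_i\}\cup\{q\}\bigr),\]
which is monotone. At most $q/2$ of its level sets are not small, so $f^{-1}(i)$ is small for at least $q/3$ indices $i\in[q-1]$. For each such index, we choose $b$ alive steps $(u,C_i)$ with $C_{i-1}\preceq_3u$. They cease to be alive, and we say that they are \emph{used by $f$}. Then we update the arcs. The number of chain functions is at most
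\begin{equation}\label{eq:functions}
3K^{14}n/(qb)\le\poly(K).
\end{equation}

When the process stops, let the \emph{height} of a useful cell be the largest number of cells on a path of arcs ending at it. Let $h(x)$ be the largest height of a useful cell $C\preceq_3x$, or $0$ if there is none. Then $h$ is monotone, is constant on cells, and takes at most $q$ values. A \emph{layer} is a level set of $h$ within a cluster.

Suppose that $(u,C)$ is still alive and $h(u)=h(C)$. Then some useful cell $C'\preceq_3u$ has height at least that of $C$, and so $C'\to C$ is not an arc. Each such pair $(C',C)$ accounts for at most $b-1\le n/q^8$ alive steps, and there are at most $q^6$ pairs. Therefore
\begin{equation}\label{eq:alive}
\text{at most $n/q^2$ alive steps $(u,C)$ have $h(u)=h(C)$.}
\end{equation}

Finally, sample $M$ chain functions independently and uniformly, and apply Lemma~\ref{lem:levels} to them. We skip this if there are no chain functions. Let $\family$ consist of the resulting family, the $2$-classes, the clusters, the cells and the layers. Its load is $O(\log K)$.

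\begin{lemma}\label{lem:segment}
Let $P$ be an unbridged segment that satisfies~\eqref{eq:clusters} and is fixed before the chain functions are sampled. Then w.h.p.\ $P$ has a splitting over $\family$ with $\Ot(q_3)$ pieces and reduced cost $\Ot(1/K)$.
\end{lemma}

\begin{proof}
Let $P$ go from $s$ to $t$. We divide it into a suffix, a prefix and a middle part, any of which may be empty.

\emph{The suffix.} Take the sets $B_a$ and $Y_a$ of Lemma~\ref{lem:ancestors} for $i=2$, so that $r\le2q_2+1$. If $\sum_a\mu(Y_a)<1/(K^2q_2)$, then by~\eqref{eq:cs} the $2$-classes split $P$ at reduced cost $O(1/K)$, and we are done. Otherwise, let $j$ be the largest index such that $Y=Y_j\cup\dots\cup Y_r$ has measure at least $1/(K^2q_2)$. The $2$-classes split the suffix $P\cap(B_j\cup\dots\cup B_r)$ at reduced cost at most
\[\sqrt{4\delta_2}+\sqrt{r/(K^2q_2)}=O(1/K).\]

Let $P'$ be the part of $P$ before this suffix, and put $Z=\{u\in A(P')\mid s\preceq_3u\}$. We count the pairs $(u,y)\in Z\times Y$ with $d(u,y)>3D$. Since $\delta_3=\Ot(1/(K^5q))\le\mu(Y)/2$, by~\eqref{eq:net2} every $u\in Z$ is in at least $|Y|/2$ of them. By~\eqref{eq:net1}, applied to the last vertex of $P$ in the $2$-class of $y$, every $y\in Y$ is in at most $\delta_2n$ of them. Hence
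\begin{equation}\label{eq:shallow}
\mu(Z)\le2\delta_2=\Ot\bigl(1/(K^2q)\bigr).
\end{equation}

\emph{The prefix.} Call a step $(u,C)$ \emph{crossing} if $C$ meets $P'$ and $s\not\preceq_3u$. Suppose that a chain function $f$ uses a crossing step $(u,C_i)$. Let $x$ be a vertex of $P$ that is not later than the last vertex of $P\cap C_i$. Then $x\preceq_3C_i$, so $f(x)\le i$. If $f(x)<i$, then $s\preceq_3x\preceq_3C_{i-1}\preceq_3u$, a contradiction. Thus the whole prefix of $P$ up to the end of $P\cap C_i$ lies in the small level set $f^{-1}(i)$. In particular $i=f(s)$, so $f$ uses at most $b$ crossing steps.

Put $\nu=\lceil n/(K^2q)\rceil$, and order the used crossing steps by the position of their cells along $P$, breaking ties arbitrarily. If there are fewer than $\nu$ of them, we let the prefix be empty. Otherwise, the last $\nu$ of them are used by at least $\nu/b$ distinct functions. By~\eqref{eq:functions}, this is a fraction of at least $1/(3K^{16})$ of all chain functions. Since $M=K^{17}$, w.h.p.\ one of them is sampled. Let $(u,C)$ be one of the last $\nu$ steps that is used by a sampled function, and let the prefix end at the last vertex of $P'\cap C$. By Lemma~\ref{lem:levels}, the prefix has a splitting with at most $q$ pieces and cost $O(1/K)$.

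\emph{The middle part.} Let $P''$ be the rest of $P'$. In both cases above, at most $\nu-1\le n/(K^2q)$ used crossing steps have a cell that meets $P''$.

The large clusters host their intersections with $P''$. By~\eqref{eq:clusters}, there are $\Ot(q/K^2)$ such clusters, of total measure $\Ot(1/q)$. By~\eqref{eq:cs}, their cost is $\Ot(1/K)$.

The remaining vertices of $P''$ lie in $\Ot(q)$ layers, because $h$ changes fewer than $q$ times along $P$. For such a layer $X$, let $Q_X$ be the longest prefix of $P''\cap X$ that ends in a useful cell; it may be empty. The vertices of $P''\cap X$ after $Q_X$ lie in cells of measure less than $(Kq_3)^{-2}$, and we use these cells as hosts. As $P$ meets $\Ot(q_3)$ cells, their total cost is $\Ot(1/K)$.

We give each nonempty $Q_X$ the host $X$. Let $C$ be the useful cell in which $Q_X$ ends, and let $u\in X\cap A(Q_X)$. Then $u$ lies in the cluster of $C$, $u\preceq_3C$ and $h(u)=h(C)$. If $u\notin Z$, then $s\not\preceq_3u$. Since $s\preceq_3C$, this implies $C\not\preceq_3u$, so $(u,C)$ is a crossing step whose cell meets $P''$. This step is either used or counted in~\eqref{eq:alive}. The layers are disjoint, so by~\eqref{eq:shallow}
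\[\sum_X\mu\bigl(X\cap A(Q_X)\bigr)\le\mu(Z)+\frac1{K^2q}+\frac1{q^2}=\Ot\Bigl(\frac1{K^2q}\Bigr).\]
By~\eqref{eq:cs}, the reduced cost of these $\Ot(q)$ pieces is $\Ot(1/K)$. In total we used $\Ot(q_3)$ pieces.
\end{proof}

The last lines of Algorithm~\ref{alg:split} turn reduced cost into cost. From now on hosts are subgraphs. A piece must be a path of its host, and the measure of a host is that of its vertex set.

\begin{lemma}\label{lem:step}
Algorithm~\ref{alg:split} is efficient. It returns $\poly(K)$ pivots and $\poly(K)$ subgraphs of $G$. Each subgraph has at most $n/K$ vertices, and together they have $O(n\log K)$ vertices and $O(m\log K)$ edges. For every fixed path $P$ of $G$ there is a random variable $z\ge1$, with $\mathbb E[z]\le1+q^2w(P)/D$, such that w.h.p.\ one of the following holds:
\begin{enumerate}
\item[(a)] $d(s,p)+d(p,t)\le7D$ for some pivot $p$ and some subpath of $P$ from $s$ to $t$;
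\item[(b)] $P$ has a splitting over the subgraphs with at most $zq^2$ pieces and cost at most $z/\sqrt K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For every $X\in\family$, apply Lemma~\ref{lem:local} with parameter $D$ to a separate copy of $G'[X]$, and take the subgraphs induced by its parts. Discard those with more than $n/K$ vertices. Using prefix sums, arrange those with at most $n/q^6$ vertices into $O(q^6\log K)$ groups, each with at most $2n/q^6$ vertices in total. Replace every group by the union of its subgraphs. The claimed sizes follow from the load of $\family$.

Apart from Lemmas~\ref{lem:local} and~\ref{lem:levels}, the algorithm performs $2q_3$ searches of radius at most $4D$ and, by~\eqref{eq:functions}, extracts $\poly(K)$ chains. An extraction consists of $\poly(K)$ parallel passes over the vertices and edges, and a computation on the $\poly(K)$ useful cells. Thus the algorithm is efficient.

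Cut $P$ at its edges outside $G'$, and then greedily into segments. Each greedy cut accounts for weight more than $D$, so the number $z_1$ of segments satisfies $\mathbb E[z_1]\le1+\Ot(q_3)w(P)/D$. If some segment is bridged, then~(a) holds. Otherwise, w.h.p.\ Lemma~\ref{lem:segment} applies to all segments. This gives $\Ot(z_1q_3)$ pieces of total reduced cost $\Ot(z_1/K)$, and each single piece has reduced cost $\Ot(1/K)$.

Let $z_2$ be the total number of edges of these pieces that the last application of Lemma~\ref{lem:local} deletes in their respective hosts. We put $z_2=0$ if the pieces are not defined. Then $\mathbb E[z_2]=\Ot(w(P)/D)$, so $z=z_1+z_2$ satisfies the required bound.

A piece $Q$ with host $X$ and $j$ deleted edges falls w.h.p.\ into $\Ot(j+1)$ subpaths, each in a part of measure at most $16\mu(X\cap A(Q))$. This measure is $\Ot(1/K^2)\le1/K$, so the part is not discarded. We obtain $\Ot(zq_3)\le zq^2$ pieces of total cost $\Ot(z/K)$. Grouping adds at most $zq^2\sqrt{2/q^6}=O(z/q)$ to the cost. The result is at most $z/\sqrt K$, which proves~(b).
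\end{proof}

\section{An almost linear time algorithm for hopsets}\label{sec:hopsets}

Write $q=K^\kappa$, where $\kappa$ is an absolute constant, and put $\varepsilon_0=1/(10\kappa)$ and $\alpha=1/2-\varepsilon_0$. By H\"older's inequality, the hosts $X_a$ in case~(b) of Lemma~\ref{lem:step} satisfy
\begin{equation}\label{eq:holder}
\sum_a\mu(X_a)^\alpha\le(zq^2)^{2\varepsilon_0}\bigl(z/\sqrt K\bigr)^{1-2\varepsilon_0}=zK^{2/5-1/2+\varepsilon_0}\le z.
\end{equation}
We first handle distances up to a bound $W\ge1$, with additive error. Algorithm~\ref{alg:bounded} shows the construction. In it, $L$ is a constant integer such that $K^{\alpha L}\ge q^3$.

\begin{algorithm}[t]
\DontPrintSemicolon
\KwIn{A graph $G$ with $N$ vertices and positive integer weights, and $W\ge1$.}
\KwOut{A set $H$ of weighted edges.}
$\gamma\gets W/(K^2N^\alpha)$\;
Build a tree of subgraphs with root $G$: at a node $x$ with graph $G_x$ on $n_x$ vertices, run Algorithm~\ref{alg:split} with $D_x=\gamma n_x^\alpha$, and make the returned nonempty subgraphs the children of $x$\;
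\For{every node $x$, and every pivot $p$ of $x$ or of a descendant at most $L$ levels below $x$}{
Search from $p$ and to $p$ in $G_x$, up to distance $2W$\;
For every vertex $v$ found, add $(p,v)$ or $(v,p)$, respectively, to $H$, weighted by the distance found\;
}
\Return $H$\;
\caption{\label{alg:bounded}Hop edges for distances up to $W$.}
\end{algorithm}

\begin{lemma}\label{lem:bounded}
There is an integer $\beta=\poly(K)N^\alpha$ with the following property. Given a graph $G=(V,E)$ with $N$ vertices and positive integer weights, and $W\ge1$, we can compute a set $H$ of $\poly(K)N$ weighted edges that decreases no distance, using $\poly(K)(N+|E|)$ work and $\poly(K)W$ depth. W.h.p., whenever $d(u,v)\le W$, the graph $G\cup H$ has a $uv$-path with at most $\beta$ edges and weight at most $d(u,v)+W/K$.
\end{lemma}

\begin{proof}
We return the union of $O(\log N)$ independent runs of Algorithm~\ref{alg:bounded}. The tree has height at most $\log N/\log K$. From one level to the next, the total numbers of vertices and of edges grow by a factor $O(\log K)\le\log N$. Since $(\log N)^{\log N/\log K}\le K$, every level has at most $KN$ vertices and $K|E|$ edges. Each node searches from $\poly(K)$ pivots, because $L$ is constant, and $D_x\le W$ for all $x$. This proves the bounds on size, work and depth. Every added edge has the weight of a path of $G$ between its ends, so no distance decreases.

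Fix a shortest path $P$ of weight at most $W$. It suffices to show that one run succeeds for $P$ with probability at least $1/2$. We define a tree of pieces whose root is $P$. A piece hosted at a node $x$ is a leaf if case~(a) of Lemma~\ref{lem:step} holds for it in $G_x$. Otherwise, its children are the pieces given by case~(b). If neither case holds, we give it no children and declare a failure. A piece is determined before the random choices at its node, and each level has at most $N$ pieces. So w.h.p.\ there is no failure.

Let $\Phi_i$ be the sum of $n_x^\alpha$ over the pieces at level $i$, where $x$ is the node hosting the piece. By~\eqref{eq:holder}, given the earlier levels, the expected contribution of the children of a piece $Q$ to $\Phi_{i+1}$ is at most
\[n_x^\alpha\bigl(1+q^2w(Q)/D_x\bigr)=n_x^\alpha+q^2w(Q)/\gamma.\]
The pieces of a level are disjoint subpaths of $P$, so $\mathbb E[\Phi_{i+1}]\le\mathbb E[\Phi_i]+q^2W/\gamma$. Moreover, $\Phi_0=N^\alpha\le W/\gamma$. By Markov's inequality, with probability at least $1/2$ there is no failure and
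\[\Phi:=\sum_i\Phi_i=\Ot(q^2W/\gamma)=\Ot(q^2K^2N^\alpha).\]
We assume this event.

Mark every piece that is a leaf or has a leaf at most $L$ levels below it. The topmost marked pieces partition $P$. Let $Q$ be one of them, hosted at $x$, and let one of its leaves within $L$ levels be hosted at $y$. Since $G_y$ is a subgraph of $G_x$, case~(a) gives a walk in $G_x$ between the ends of $Q$ that passes through a pivot of $y$ and has weight at most $w(Q)+7D_y\le2W$. Hence $Q$ can be replaced by at most two edges of $H$, with additive error at most $7D_y$.

If $Q=P$ is the root, the error is at most $7\gamma N^\alpha=7W/K^2\le W/K$. Otherwise the parent of $Q$ is not marked, so $y$ is exactly $L$ levels below $x$. Then $n_y\le n_x/K^L$, and $D_y\le\gamma n_x^\alpha/q^3$. The total error is at most $7\gamma\Phi/q^3=\Ot(W/q)\le W/K$. There are at most $\Phi$ pieces. Together with the edges of $P$ between consecutive pieces, the replacement has at most $3\Phi\le\beta$ edges.
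\end{proof}

\mainTheorem*

\begin{proof}
Let $\beta$ be as in Lemma~\ref{lem:bounded}, put $W=(K+2)\beta$, and let $w_{\max}\ge1$ bound the weights of $G$. We perform $\lceil\log_2N\rceil$ rounds, each on $G$ together with all edges added before. In a round, we do the following for each power of two $\Delta$ with $1\le\Delta\le4Nw_{\max}$. Put $\sigma=\Delta/(K\beta)$ and apply Lemma~\ref{lem:bounded} with the weights $w'(e)=\lfloor w(e)/\sigma\rfloor+1$. A returned edge of weight $x$ is added with weight $\lfloor\sigma x\rfloor$. No distance decreases, because $\sigma w'\ge w$ and distances are integers.

Consider a path $P$ with at most $2\beta$ edges and weight at most $2Nw_{\max}$, and take the smallest $\Delta\ge w(P)$. Then $w'(P)\le w(P)/\sigma+2\beta\le W$. After the round, w.h.p.\ its ends are joined by a path with at most $\beta$ edges and weight at most
\[w(P)+2\beta\sigma+\sigma W/K\le w(P)+4\Delta/K.\]
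If $w(P)>0$, this is at most $(1+8/K)w(P)$. If $w(P)=0$, the new weight is an integer smaller than $1$, so it is $0$.

By cutting a path into subpaths with at most $2\beta$ edges, we see that a round turns hopbound $2^i\beta$ into $2^{i-1}\beta$ for $i\ge1$, and loses a factor of at most $1+8/K$ in weight. After all rounds, the hopbound is $\beta$ and the approximation factor is $(1+8/K)^{\lceil\log_2N\rceil}\le1+2^{-\sqrt{\log N}}$. In particular, all paths used in this argument have weight at most $2Nw_{\max}$.

There are $O(\log^2N)$ applications of Lemma~\ref{lem:bounded}, and each adds $\poly(K)N$ edges. The work is thus $\poly(K)|E|=|E|^{1+o(1)}$. The hopbound and the depth are $\poly(K)N^\alpha=N^{1/2-\varepsilon_0+o(1)}$. We take $\varepsilon=\varepsilon_0/2$.
\end{proof}

To obtain exact distances we use two published reductions, both for directed graphs with polynomially bounded integer weights.
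\begin{itemize}
\item[--] Rozho\v{n} et~al.~\cite{RHM23} reduce exact SSSP with non-negative weights to $\Ot(1)$ computations of $(1+1/\mathrm{polylog}\,N)$-approximate single-source distances, in non-negatively weighted directed graphs with $O(|V|)$ vertices and $O(|E|)$ edges. The reduction itself uses $\Ot(|E|)$ work and $\Ot(1)$ depth.
\item[--] Ashvinkumar et~al.~\cite{ABC24} turn a parallel algorithm for exact SSSP with non-negative weights into a randomized one that allows negative weights. The work and the depth grow by a factor $N^{o(1)}$.
\end{itemize}

\ssspCorollary*

\begin{proof}
By these reductions, it suffices to approximate distances under non-negative weights. Compute the hopset $H$ of Theorem~\ref{thm:main}. For every $\Delta$, round the weights of $G\cup H$ as in its proof, search from the source up to distance $W$, and convert each distance $x$ found to $\lfloor\sigma x\rfloor$. For every vertex, keep the smallest value obtained. This value is at least its distance from the source. Rounding adds at most $\Delta/K$ to a path with at most $\beta$ edges, so the value is within a factor $1+O(2^{-\sqrt{\log N}})$ of the distance. Including both reductions, the work is $|E|^{1+o(1)}$ and the depth is $N^{1/2-\varepsilon_0+o(1)}=O(N^{1/2-\varepsilon})$.
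\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC24} V.~Ashvinkumar, A.~Bernstein, N.~Cao, C.~Grunau, B.~Haeupler, Y.~Jiang, D.~Nanongkai, and H.-H.~Su. Parallel, distributed, and quantum exact single-source shortest paths with negative edge weights. In \emph{ESA}, 2024.

\bibitem{ABPS26} V.~Ashvinkumar, A.~Bernstein, M.~Probst Gutenberg, and T.~Saranurak. Parallel reachability and shortest paths on non-sparse digraphs: Near-linear work and sub-square-root depth. arXiv:2605.03892, 2026.

\bibitem{BBB25} B.~Bals, J.~Blikstad, G.~Bodwin, D.~Dadush, S.~Forster, and Y.~Nazari. Greedy algorithms for shortcut sets and hopsets. arXiv:2511.20111, 2025.

\bibitem{BDH26} B.~Bals, D.~Dadush, G.~Hoppenworth, Y.~Nazari, and R.~Rao K.N. Faster directed hopsets, distance preservers, and deterministic shortcut sets. arXiv:2610.12057, 2026.

\bibitem{BW23} A.~Bernstein and N.~Wein. Closing the gap between directed hopsets and shortcut sets. In \emph{SODA}, 2023.

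\bibitem{BH23} G.~Bodwin and G.~Hoppenworth. Folklore sampling is optimal for exact hopsets: Confirming the $\sqrt n$ barrier. In \emph{FOCS}, 2023.

\bibitem{BG11} J.~Bourgain and L.~Guth. Bounds on oscillatory integral operators based on multilinear estimates. \emph{Geometric and Functional Analysis}, 21, 2011.

\bibitem{Cac23} M.~C\'aceres. Minimum chain cover in almost linear time. In \emph{ICALP}, 2023. arXiv:2305.02166.

\bibitem{CKR05} G.~C\u{a}linescu, H.~Karloff, and Y.~Rabani. Approximation algorithms for the 0-extension problem. \emph{SIAM Journal on Computing}, 34, 2005.

\bibitem{CF23} N.~Cao and J.~T. Fineman. Parallel exact shortest paths in almost linear work and square root depth. In \emph{SODA}, 2023.

\bibitem{CFR20} N.~Cao, J.~T. Fineman, and K.~Russell. Efficient construction of directed hopsets and parallel approximate shortest paths. In \emph{STOC}, 2020.

\bibitem{Coh97} E.~Cohen. Size-estimation framework with applications to transitive closure and reachability. \emph{Journal of Computer and System Sciences}, 55, 1997.

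\bibitem{Fin18} J.~T. Fineman. Nearly work-efficient parallel algorithm for digraph reachability. In \emph{STOC}, 2018.

\bibitem{GL21} W.~T. Gowers and J.~Long. The length of an $s$-increasing sequence of $r$-tuples. \emph{Combinatorics, Probability and Computing}, 30, 2021. arXiv:1609.08688.

\bibitem{JLS19} A.~Jambulapati, Y.~P. Liu, and A.~Sidford. Parallel reachability in almost linear work and square root depth. In \emph{FOCS}, 2019.

\bibitem{KS97} P.~N. Klein and S.~Subramanian. A randomized parallel algorithm for single-source shortest paths. \emph{Journal of Algorithms}, 25, 1997.

\bibitem{KP22a} S.~Kogan and M.~Parter. New diameter-reducing shortcuts and directed hopsets: Breaking the $O(\sqrt n)$ barrier. In \emph{SODA}, 2022.

\bibitem{KP22b} S.~Kogan and M.~Parter. Beating matrix multiplication for $n^{1/3}$-directed shortcuts. In \emph{ICALP}, 2022.

\bibitem{KP23} S.~Kogan and M.~Parter. Faster and unified algorithms for diameter reducing shortcuts and minimum chain covers. In \emph{SODA}, 2023.

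\bibitem{RHM23} V.~Rozho\v{n}, B.~Haeupler, A.~Martinsson, C.~Grunau, and G.~Zuzic. Parallel breadth-first search and exact shortest paths and stronger notions for approximate distances. In \emph{STOC}, 2023.

\bibitem{Tis07} A.~Tiskin. Packing tripods: Narrowing the density gap. \emph{Discrete Mathematics}, 307, 2007.

\bibitem{UY91} J.~D. Ullman and M.~Yannakakis. High-probability parallel transitive-closure algorithms. \emph{SIAM Journal on Computing}, 20, 1991.

\end{thebibliography}
\end{document}
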